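\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Singularities of Uniformly Parabolic Equations]{Existence of Finite-Time Singularities for Uniformly Parabolic Equations with Smooth Nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{Sil22}, Silvestre gave a numerically verified example of a fully nonlinear uniformly parabolic equation whose solution develops an isolated singularity.
We prove that this happens for an explicit real-analytic equation in $\R^5$, and that the solution can go on to lose any given H\"older exponent of its gradient.
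We also show that gradient flows of smooth, uniformly convex functionals can lose Lipschitz continuity in every dimension $n\ge3$ and boundedness in every dimension $n\ge5$; these two ranges are optimal.
\end{abstract}

\maketitle

\section{Introduction}

A function $u$ on $\R^n\times[0,\infty)$ solves a fully nonlinear uniformly parabolic equation if
\begin{equation}\label{FN}
\partial_t u=F(D^2u),\qquad cI\le DF\le CI,
\end{equation}
for some constants $0<c\le C$.
Viscosity solutions exist for all time and have H\"older continuous spatial gradient.
If $F$ and the initial data are smooth, the solution is smooth for a short time.
It stays smooth when $F$ is convex or concave, by the Evans--Krylov theorem, and when $n\le2$ \cite{And04}.
Must it always stay smooth?

The singular stationary solutions of Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV12, NV13} do not decide this, since they are singular from the start.
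Silvestre \cite{Sil22} took up the question.
He ruled out isolated singularities of solutions that are analytic elsewhere and homogeneous at the singular time, and he gave a non-homogeneous example in $\R^5$.
There the solution is written down first and $F$ is obtained by a Lipschitz extension.
The inequality that makes the extension possible is checked numerically.
We give a proof that uses no numerics, with a real-analytic $F$ and a stronger loss of regularity.

\begin{thm}\label{abr1}
For every $\alpha\in(0,1)$ there are a real-analytic $F$ satisfying the bounds in \eqref{FN}, real-analytic Schwartz initial data on $\R^5$, and times $0<T\le T_*<\infty$ with the following properties.
The solution is smooth on $\R^5\times[0,T]$ except at the point $(0,T)$, where it is not twice differentiable in space.
Moreover,
$$\sup|\partial_tu|<\infty\qquad\text{and}\qquad u(\cdot,T_*)\notin C^{1,\alpha}_{loc}(\R^5).$$
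\end{thm}

The same question arises in the parabolic form of Hilbert's nineteenth problem, which concerns the gradient flow
\begin{equation}\label{GF}
\partial_tu=\dv DG(Du),\qquad cI\le D^2G\le CI,
\end{equation}
for vector-valued $u$.
Ne\v{c}as and \v{S}ver\'ak \cite{NS91} proved that $Du$ is locally H\"older continuous if $n\le2$, and that $u$ is locally H\"older continuous if $n\le4$.
In higher dimensions \v{S}ver\'ak and Yan \cite{SY02} found non-Lipschitz and unbounded stationary solutions.
Singularity formation is known for linear systems with rough coefficients and for systems whose coefficients depend on $u$ \cite{SJ95, Moo17}.
To our knowledge it has not been established for \eqref{GF}.

\begin{thm}\label{abr2}
For every $n\ge3$ there are a smooth $G$ satisfying the bounds in \eqref{GF} and Schwartz initial data on $\R^n$ whose solution fails to be locally Lipschitz at some positive time.
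If $n\ge5$, they can be chosen so that the solution fails to be locally bounded.
\end{thm}

The precise statements are theorems \ref{full1} and \ref{full2}.
The mechanism has an analogue in mean curvature flow.
Vel\'azquez \cite{V94} constructed flows in which a smooth desingularization of the Simons cone collapses onto the cone.
Stolarski \cite{Sto23} showed that if the scale of the desingularization vanishes to high enough order, then the speed stays bounded although the curvature blows up.
For \eqref{FN} the maximum principle always bounds the speed, so any singularity has to be of this kind.
We use a collapse whose speed is negligible compared with the individual second-order terms of the equation.
Such a collapse is a subsolution as soon as the \emph{static} profile is a strict subsolution.
This is an open condition on the equation, which is why $F$ and $G$ can be smooth.

Forcing blow-up with a shrinking subsolution goes back to Chang, Ding and Ye \cite{CDY92}.
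Our angular profiles are Cartan's cubic, as in \cite{NTV12, NV13, Sil22}, and the map used in \cite{SY02}.
Silvestre's example is also the product of Cartan's cubic and a collapsing radial profile.

Section \ref{secParam} describes the symmetry classes.
Section \ref{secResults} states the main results and the estimates we quote.
Section \ref{secBarrier} constructs the collapsing barriers, and section \ref{secFN} applies them to \eqref{FN}.
Section \ref{secFirst} analyzes the first singular time, and section \ref{secGF} treats \eqref{GF}.
The appendices contain two computations and the order in which constants are chosen.

\section{Parametrizations of Invariant Functions}\label{secParam}

Let $\mathbb S_n$ be the space of trace-free symmetric $n\times n$ matrices with the Frobenius norm.

\subsection{Symmetric Functions on $\R^5$}
Identify $\R^5$ with $\mathbb S_3$.
Call a function $u$ \emph{symmetric} if
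$$u(gxg^{T})=u(x)\quad\text{for all }g\in O(3),\qquad u(-x)=-u(x).$$
Set
$$P(x)=3\sqrt6\,\det x,\qquad p=P/|x|^3,\qquad \Omega=\{P>0\}.$$
Every $x$ is conjugate to
$$\sqrt{2/3}\;r\diag\big(\cos\theta,\ \cos(\theta+\tfrac{2\pi}3),\ \cos(\theta+\tfrac{4\pi}3)\big),\qquad r=|x|,\quad 0\le\theta\le\tfrac\pi3 .$$
Then $p=\cos3\theta$, and $\Omega$ is the connected cone $\{r>0,\ \theta<\pi/6\}$.
Its boundary is smooth away from $0$, and $\dist(x,\partial\Omega)$ is comparable to $|x||p|$.

A matrix in $\partial\Omega$ is conjugate to its negative, so symmetric functions vanish on $\partial\Omega$.
The only symmetric polynomial of degree at most two is $0$.
Hence a smooth symmetric function is $O(|x|^3)$ at the origin.

\begin{lem}\label{hess}
Let $u=f(r)p$ and put $a=f/r^2$, $b=f'/r$, $d=f''$.
In a suitable orthonormal frame,
$$D^2u=\begin{pmatrix}dp&-3(b-a)\sin3\theta\\-3(b-a)\sin3\theta&(b-9a)p\end{pmatrix}\oplus\diag(\mu_0,\mu_1,\mu_2),$$
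$$\mu_k=(b-3a)p-6a\cos\big(\theta+\tfrac{2\pi k}3\big).$$
In particular $\Delta u=(d+4b-18a)p$.
\end{lem}

The proof is in appendix \ref{appComp}.

\subsection{Equivariant Maps on $\R^n$}
Let $n\ge3$.
Call $u:\R^n\to\mathbb S_n$ \emph{equivariant} if $u(gx)=gu(x)g^T$ for all $g\in O(n)$.
Equivalently,
$$u=f(r)\Phi(\omega),\qquad x=r\omega,\qquad\Phi(\omega)=\sqrt{\tfrac n{n-1}}\,\big(\omega\otimes\omega-\tfrac1nI\big).$$
We have $|\Phi|=1$ and
$$Du=f'E_1+\frac frE_2,\qquad E_1=\Phi\otimes\omega,\quad E_2=\nabla_{S^{n-1}}\Phi .$$

\begin{lem}\label{gram}
Put $Y_1=2E_1+E_2$ and $Y_3=-nE_1+E_2$.
For $s=\omega\cdot\omega'$,
\begin{gather*}
\langle Y_1(\omega),Y_1(\omega')\rangle=2(n+2)s,\qquad\langle Y_1(\omega),Y_3(\omega')\rangle=0,\\
\langle Y_3(\omega),Y_3(\omega')\rangle=n(n+2)Q(s),\qquad Q(s)=\frac{(n+2)s^3-3s}{n-1}.
\end{gather*}
Moreover $0\le1-Q(s)\le\frac{3(n+1)}{n-1}(1-s)$ on $[-1,1]$.
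\end{lem}

This too is proved in appendix \ref{appComp}.

\begin{remark}
We write $A\lesssim B$ if $A\le CB$ for a constant $C$ independent of the point and time considered, and $A\sim B$ if also $B\lesssim A$.
\end{remark}

\section{The Equations and the Main Results}\label{secResults}

For a symmetric $5\times5$ matrix $M$ with eigenvalues $m_1,\dots,m_5$, let $\sigma(M)$ be the unique solution of
$$\sum_{i=1}^5\arctan(m_i-\sigma)=0 .$$
It is a smoothed median of the eigenvalues.
By the implicit function theorem $\sigma$ is real-analytic, with
$$D\sigma=\frac{(I+(M-\sigma I)^2)^{-1}}{\tr\,(I+(M-\sigma I)^2)^{-1}}.$$
Given $\beta\in(1,2)$, define
\begin{equation}\label{defF}
F(M)=\sigma(M)+\frac\kappa{36}\tr M,\qquad\kappa=\frac{\beta-1}4 .
\end{equation}
Then $F$ is real-analytic, odd and orthogonally invariant, and $\frac\kappa{36}I\le DF\le2I$.

Let $C_b^\infty$ denote the smooth functions all of whose derivatives are bounded.
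The \emph{first singular time} $T$ of a solution is the supremum of the times $t$ with $u\in C_b^\infty(\R^5\times[0,t])$.

\begin{thm}\label{full1}
Let $\beta\in(1,2)$ and let $F$ be given by \eqref{defF}.
There are $K_0,T_*<\infty$ such that the following holds.
If $u_0\in C_b^\infty(\R^5)$ is symmetric and $u_0\ge K_0Pe^{-|x|}$ on $\Omega$, then the bounded viscosity solution of \eqref{FN} with initial data $u_0$ satisfies
\begin{equation}\label{lower}
u(x,T_*)\gtrsim|x|^\beta p(x)\qquad\text{on }\Omega\cap B_1 .
\end{equation}
Its first singular time $T$ lies in $(0,T_*]$, and
\begin{enumerate}
\item $u$ is smooth on $(\R^5\times[0,T])\setminus\{(0,T)\}$, with $\partial_tu$ and $D^2u$ bounded there;
\item $\sup_{B_r}|u(\cdot,T)|\sim r^2$ as $r\to0$, and $u(\cdot,T)$ is not twice differentiable at $0$;
\item for some $\gamma\in(0,1)$ and all $t<T$ near $T$,
$$\Lambda(t):=\|D^3u(\cdot,t)\|_{L^\infty}\gtrsim(T-t)^{-1/(2-\gamma)};$$
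\item for some $t_i\nearrow T$ and $\Lambda_i=\Lambda(t_i)$, the functions $\Lambda_i^2u(x/\Lambda_i,\,t_i+s/\Lambda_i^2)$ converge in $C^\infty_{loc}(\R^5\times(-\infty,0])$ to a time-independent solution of $F(D^2W)=0$ that has bounded Hessian and is not a quadratic polynomial.
\end{enumerate}
\end{thm}

So the first singularity has the structure of those in \cite{V94, Sto23}: it has bounded speed, it forms below the parabolic scale, and its blow-up limit is stationary.
The proof is completed at the end of section \ref{secFirst}.

For $n\ge3$ define $\beta_n\in(-n,2)$ by
$$\frac{2-\beta_n}{n+\beta_n}=\sqrt{\frac{n-1}{3(n+1)}} .$$
These numbers decrease with $n$, and $\beta_3<1$ and $\beta_5<0$.
They are the exponents that occur for the stationary examples in \cite{SY02}.

\begin{thm}\label{full2}
Let $n\ge3$ and $\beta\in(\beta_n,1)$.
There are a smooth $G:\mathbb S_n\otimes\R^n\to\R$ satisfying the bounds in \eqref{GF} and constants $K_0,T_*<\infty$ such that the following holds.
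If $u_0=f_0(r)\Phi$ is a Schwartz function with $f_0\ge K_0r^2e^{-r}$, then the $L^2$ gradient flow \eqref{GF} starting at $u_0$ is equivariant, is smooth for a short time, and satisfies
$$|u(x,T_*)|\gtrsim|x|^\beta\qquad\text{for almost every }x\in B_1 .$$
\end{thm}

The proof is given in section \ref{secGF}.

\subsection{Quoted Estimates}
Besides Schauder theory we use the following facts.
All operators are uniformly elliptic, and in (a), (b) and (d) the function $F$ is smooth with $F(0)=0$.

\begin{enumerate}
\item[(a)] For data in $C_b^\infty$, equation \eqref{FN} has a unique bounded viscosity solution.
Bounded sub- and supersolutions obey the comparison principle.
The solution lies in $C_b^\infty$ for a short time, and remains there as long as $\|D^3u\|_{L^\infty}$ stays bounded \cite{CIL92, Lie96}.

\item[(b)] Bounded solutions of $\partial_tz=a^{ij}z_{ij}+b^iz_i+h$, with bounded measurable coefficients and bounded $h$, satisfy interior H\"older estimates.
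If $z$ vanishes on a smooth piece of the lateral boundary, then $z/\dist$ is locally bounded there.
If that piece is flat, the normal derivative satisfies a H\"older estimate on it.
The gradient of a bounded solution of \eqref{FN} satisfies an interior H\"older estimate \cite{Kry83, Wan92, Lie96}.

\item[(c)] In two variables, let $U$ be a bounded solution of $\tilde F(D^2U,y)=h(y)$, where $h$ and $\tilde F(M,\cdot)$ are H\"older continuous, uniformly in $M$.
Then $D^2U$ satisfies an interior H\"older estimate.
This is \cite{Nir53} combined with \cite[Theorem 8.1]{CC95}.

\item[(d)] There is $\varepsilon_0>0$ such that a solution of \eqref{FN} with $|u|\le\varepsilon_0$ on $B_1\times(-1,0]$ satisfies a parabolic $C^{2,1/2}$ estimate on $B_{1/2}\times(-\frac14,0]$ \cite{Sav07, Wan13}.

\item[(e)] Solutions of $a^{ij}z_{ij}=h$ obey Harnack's inequality if $z\ge0$.
For every $q>0$ they satisfy $\sup_{B_{1/2}}|z|\lesssim\|z\|_{L^q(B_1)}+\|h\|_{L^\infty(B_1)}$ \cite[Theorems 4.3 and 4.8]{CC95}.
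\end{enumerate}

\section{Collapsing Barriers}\label{secBarrier}

This section treats both equations.
Let $j\in\{2,3\}$, $\beta<j-1$ and $\vartheta\in(0,1]$.
Choose $L>1$ and a smooth function $m:(0,\infty)\to[\beta,j]$ with
$$m=j\text{ on }(0,1],\qquad m=\beta\text{ on }[L,\infty),\qquad|\xi m'(\xi)|\le\vartheta .$$
Define $\varphi$ by $\xi\varphi'=m\varphi$ and $\varphi(1)=1$.
Then $\varphi=\xi^j$ on $(0,1]$, $\varphi\ge\xi^\beta$ on $[1,\infty)$, and $\varphi=c_*\xi^\beta$ on $[L,\infty)$ for a constant $c_*$.
The profile $\lambda^\beta\varphi(r/\lambda)$ desingularizes the cone $c_*r^\beta$ at scale $\lambda$.

Let $\cN$ be a local operator on functions of $r>0$, and write $a=f/r^{j-1}$.
Assume that there are $C_0,c_0>0$ and $\bar a\ge1$ such that:
\begin{enumerate}
\item[(H1)] $|\cN[f]|\le C_0(|f''|+|f'|/r+|f|/r^2)$ for every $f$;
\item[(H2)] if $f=A\lambda^\beta\varphi(r/\lambda)$ with $A,\lambda>0$, then $\cN[f]\ge c_0f/r^2$ wherever $a\ge\bar a$;
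\item[(H3)] if $f=Ar^j$ with $A>0$, then $\cN[f]\ge c_0a^2f/r^2$ wherever $a\le\bar a$.
\end{enumerate}

\begin{prop}\label{barrier}
There are $K_0,T_*<\infty$ and a smooth $f>0$ on $(0,\infty)\times[0,T_*)$ such that
$$\partial_tf\le\cN[f],\qquad f(r,0)\le K_0r^je^{-r},\qquad\lim_{t\nearrow T_*}f(r,t)\gtrsim r^\beta\quad(r\le1).$$
Locally uniformly in $t<T_*$, the function $f$ is a multiple of $r^j$ near $r=0$ and a multiple of $e^{-r}$ for $r\ge2$.
\end{prop}

\begin{proof}
Fix a smooth $\zeta>0$ with $\zeta=1$ on $(0,1]$ and $\zeta=r^{-\beta}e^{-r}$ on $[2,\infty)$.
Set
$$f=A\lambda^\beta\varphi(r/\lambda)\zeta(r),\qquad\lambda(t)=\frac{T_*-t}{LT_*},\qquad A(t)=\bar a\,e^{K(T_*-t)},$$
where $T_*=(j-\beta)L/c_0$ and $K>0$ is chosen below.
Note that $L\lambda\le1$ and $A\ge\bar a\ge1$.
Only the differential inequality needs proof.

For $r\ge1$ we have $f=Ac_*r^\beta\zeta$, so $\partial_tf=-Kf$.
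By (H1), $\cN[f]\ge-Cf$ there, with $C$ independent of $A$.
Take $K=C$.

For $\lambda\le r\le1$ we have $a\ge Ar^{\beta-j+1}\ge\bar a$.
Hence $\cN[f]\ge c_0f/r^2$ by (H2).

For $r\le\lambda$ we have $a=A\lambda^{\beta-j}r\ge r/\lambda$.
Whichever of (H2) and (H3) applies gives $\cN[f]\ge c_0f/\lambda^2$.

Thus $\cN[f]\ge0$ for $r\le1$, and $\cN[f]\ge c_0f/(L\lambda)^2$ for $r\le L\lambda$.
On the other hand, for $r\le1$,
$$\partial_tf=-Kf+\frac{m(r/\lambda)-\beta}{T_*-t}\,f .$$
The last term vanishes for $r\ge L\lambda$.
For $r\le L\lambda$ it is at most
$$\frac{(j-\beta)f}{LT_*\lambda}=\frac{c_0f}{L^2\lambda}\le\frac{c_0f}{(L\lambda)^2}.\qedhere$$
\end{proof}

\begin{remark}
In the core $r\le L\lambda$ the speed of the barrier is $O(\lambda^{\beta-1})$, while $f/\lambda^2$ has size $\lambda^{\beta-2}$.
For $\beta>1$ the speed is therefore bounded while the second derivatives blow up, as in \cite{Sto23}.
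\end{remark}

\section{Loss of Regularity for the Fully Nonlinear Equation}\label{secFN}

Let $F$ be given by \eqref{defF}, and let $a,b,d$ be as in lemma \ref{hess}.

\begin{lem}\label{static}
There is $\bar a\ge1$ such that
$$F\big(D^2(fp)\big)\ge\tfrac12\kappa ap$$
at every point of $\Omega$ where $a\ge\bar a$, $b\ge\beta a$ and $d\ge2\kappa a$.
\end{lem}

\begin{proof}
Put $M=D^2(fp)-\kappa apI$ and $\psi=\frac\pi6-\theta\in(0,\frac\pi6]$.
Then $p=\sin3\psi$, so $2\sin\psi\le p\le3\sin\psi$.
We split the eigenvalues of $M$ into a single one and two pairs.

Since $\cos(\theta+\frac{4\pi}3)=-\sin\psi$,
$$\mu_2=(b-3a)p+6a\sin\psi\ge(b-a)p\ge4\kappa ap .$$
If $\kappa a\ge1$, the corresponding eigenvalue of $M$ is at least $p$.
Its arctangent is then at least $\pi p/4$.

Next, $\cos(\theta+\frac{2\pi}3)\le-\frac12$ and $b\ge a$ give
$$\mu_1\ge a,\qquad\mu_0+\mu_1=2(b-3a)p-6a\sin\psi\ge-7ap .$$

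Finally, the $2\times2$ block in lemma \ref{hess} has trace at least $-8ap$.
Its larger eigenvalue is at least $dp\ge2\kappa ap$.
That eigenvalue is also at least the smaller diagonal entry plus the absolute value of the off-diagonal one, hence at least $(12\kappa\sqrt{1-p^2}-8p)a$.

Since $\kappa<\frac14$, each of the two pairs $(y,z)$ of eigenvalues of $M$ therefore satisfies
$$y\ge c_1a,\qquad y+z\ge-9ap,$$
where
$$c_1=\min_{0\le p\le1}\max\big\{\kappa p,\ 12\kappa\sqrt{1-p^2}-9p\big\}>0 .$$
If $y+z\ge0$, then $\arctan y+\arctan z\ge0$.
Otherwise
$$\arctan y+\arctan z=-\int_y^{-z}\frac{ds}{1+s^2}\ge-\frac{9p}{c_1^2a}.$$
So the five arctangents sum to at least $p\big(\frac\pi4-\frac{18}{c_1^2a}\big)$, which is nonnegative for large $a$.
This means $\sigma(D^2(fp))\ge\kappa ap$.
The lemma follows because $\Delta(fp)\ge-18ap$.
\end{proof}

\begin{lem}\label{hypFN}
The operator $\cN[f](r)=\inf_{\Omega\cap\partial B_r}F(D^2(fp))/p$ satisfies (H1)--(H3) with $j=3$ and $\vartheta=2\kappa$.
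\end{lem}

\begin{proof}
At $\theta=\pi/6$ the spectrum in lemma \ref{hess} is $\{0,\pm3\sqrt3a,\pm3(b-a)\}$, so $F$ vanishes there.
The matrix in that lemma is Lipschitz in $\theta$ with constant $C(|a|+|b|+|d|)$, and $\frac\pi6-\theta\lesssim p$.
This gives (H1).

For the profiles in (H2),
$$b=ma\ge\beta a,\qquad d=\big(m(m-1)+\xi m'\big)a\ge2\kappa a .$$
So (H2) follows from lemma \ref{static}.

For $f=Ar^3$ we have $b=3a$ and $d=6a$.
The Laplacian vanishes, the $2\times2$ block has eigenvalues $\pm6a$, and
$$\prod_{k=0}^2(1+i\mu_k)=1+27a^2+54i\,a^3p .$$
The real part is positive for all $a$.
By continuity from $a=0$, the five arctangents sum to $\arctan\frac{54a^3p}{1+27a^2}$.
Since $\arctan$ is $1$-Lipschitz, $\sigma$ is at least one fifth of this sum.
This gives (H3).
\end{proof}

\begin{cor_placeholder}
\end{cor_placeholder}

\begin{prop}\label{loss}
Take $K_0$ and $T_*$ from proposition \ref{barrier}, and let $u$ be as in theorem \ref{full1}.
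Then $u$ is symmetric, $u\ge0$ on $\Omega\times[0,T_*]$, and \eqref{lower} holds.
Moreover $0<T\le T_*$ and $|\partial_tu|\le\|F(D^2u_0)\|_{L^\infty}$.
\end{prop}

\begin{proof}
Since $F$ is odd and orthogonally invariant, uniqueness shows that $u$ is symmetric.
In particular $u=0$ on $\partial\Omega$.

With $f$ from proposition \ref{barrier}, $fp$ is a bounded smooth subsolution on $\Omega\times[0,T_*)$.
It vanishes on $\partial\Omega$ and lies below $u_0$ initially.
Hence $u\ge fp\ge0$ on $\Omega$, and letting $t\nearrow T_*$ gives \eqref{lower}.
As $\beta<3$, the function $u(\cdot,T_*)$ is not smooth.
Together with (a), this gives $0<T\le T_*$.

The bound on $\partial_tu$ follows by comparing $u$ first with $u_0\pm t\|F(D^2u_0)\|_{L^\infty}$ and then with its own time translates.
\end{proof}

\section{The First Singular Time}\label{secFirst}

\subsection{Estimates Away from the Origin}
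Away from the origin the symmetry leaves only two effective variables.
A related regularity theorem for axially symmetric elliptic problems appears in \cite{NV12}.

\begin{lem}\label{away}
Let $u$ be a smooth symmetric solution of \eqref{FN} on $\R^5\times(-1,0]$.
Suppose that $|x_0|\ge2$ and that $|u|+|\partial_tu|\le C_1$ on $B_1(x_0)\times(-1,0]$.
Then $|D^ku(x_0,0)|\le C(k,C_1,\beta)$ for every $k$.
\end{lem}

\begin{proof}
All estimates below hold on successively smaller cylinders centered at $(x_0,0)$.
The function $\partial_tu$ solves the linearized equation, so (b) gives H\"older bounds for $Du$ and $\partial_tu$.

After conjugating, we may assume that $x_0$ is diagonal and that its third entry differs from each of the other two by at least $1$.
Let $\mathcal B\subset\mathbb S_3$ be the three-dimensional space $\{x_{13}=x_{23}=0\}$, and put $v=u|_{\mathcal B}$.
Conjugation by $\diag(1,1,-1)$ shows that along $\mathcal B$ the gradient $Du$ lies in $\mathcal B$ and the Hessian preserves $\mathcal B$ and $\mathcal B^\perp$.

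Let $\Xi$ range over the antisymmetric matrices with $\Xi_{12}=0$.
For $x\in\mathcal B$ near $x_0$, the map $\Xi\mapsto[\Xi,x]$ is an isomorphism onto $\mathcal B^\perp$.
Its inverse is bounded, together with its derivatives in $x$, uniformly in $x_0$.
By \eqref{equiv}, the restriction of $D^2u$ to $\mathcal B^\perp$ is therefore a matrix $S(x,Dv)$ that is linear in $Dv$, with smooth bounded coefficients.
Thus
$$\partial_tv=F\big(D^2v\oplus S(x,Dv)\big).$$

Let $y=\sqrt2\,x_{12}$, and note that $v$ is even in $y$.
Differentiating the last equation shows that $z=\partial_yv$ solves a linear equation as in (b), and $z=0$ on $\{y=0\}$.
Hence $\partial_y^2v$ satisfies a H\"older estimate on $\{y=0\}$, which is the plane of diagonal matrices.

Let $U$ be the restriction of $u$ to this plane.
There $D^2u=D^2U\oplus\partial_y^2v\oplus S$, and the last two blocks are H\"older continuous.
At each fixed time, the equation $F(D^2u)=\partial_tu$ is thus an equation for $U$ of the form (c).
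So $D^2U$, and with it $\Delta u$, satisfies a H\"older estimate on the plane.

The function $\Delta u$ depends only on the ordered eigenvalues of $x$, which are Lipschitz in $x$.
It therefore satisfies a H\"older estimate in a full neighborhood of $x_0$.
The Schauder estimate for the Laplacian now gives a spatial H\"older bound for $D^2u$.
Interpolating with the bound on $\partial_tu$ gives a H\"older bound in time.
Parabolic Schauder estimates for the derivatives of $u$ finish the proof.
\end{proof}

\subsection{Boundedness of the Hessian}
Let $u$ be as in theorem \ref{full1}, and put $r_0=\min\{1,\sqrt T/2\}$.
On $[0,T)$ the function $\partial_tu$ is bounded, solves the linearized equation, and vanishes on $\partial\Omega$.
Apply the interior estimate in (b) at scale $r_0$ and the boundary estimate at scale $|x|$.
For some $\gamma\in(0,1)$ and $C_2<\infty$ this gives
\begin{equation}\label{speed}
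|\partial_tu|\le C_2\min\{|x|^\gamma,\ |p|\}\qquad\text{for }|x|\le r_0,\quad T/2\le t<T .
\end{equation}

\begin{prop}\label{quad}
For $3T/4\le t<T$ and $k\ge2$,
$$|u|\lesssim|x|^2,\qquad|D^ku|\le C_k\big(1+|x|^{2-k}\big).$$
\end{prop}

\begin{proof}
Fix $t\in[T/2,T)$ and $r\le r_0$, and put $\tilde u(x)=r^{-2}u(rx,t)$.
Then $F(D^2\tilde u)$ is bounded, and it is at most $C_2p$ on $\Omega\cap B_1$.
Since $F(0)=0$, the function $\tilde u$ solves a linear uniformly elliptic equation with bounded right-hand side.
It is nonnegative on $\Omega$.

Fix a unit vector $e$ with $p(e)=1$.
Harnack's inequality and the barrier in Hopf's lemma give
$$\tilde u\ge Ap\quad\text{on }\Omega\cap\partial B_1,\qquad A=c\,\tilde u(e)-C,$$
with $c,C>0$ independent of $r$ and $t$.

Suppose that $A>\max\{\bar a,\,2C_2/\kappa\}$.
Lemma \ref{static} applies to $w=A|x|^\beta p$ on $\Omega\cap B_1$ and gives
$$F(D^2w)>C_2p\ge F(D^2\tilde u).$$
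So $\tilde u-w$ has no interior minimum, and $\tilde u\ge w$ on $\Omega\cap B_1$.
This is impossible, because $t<T$ and hence $\tilde u=O(|x|^3)$.
Therefore $\tilde u(e)\lesssim1$.

Iterating Harnack's inequality along chains of balls, and using that $\tilde u$ is odd, we find an exponent $N_1$ with
$$|\tilde u|\lesssim\dist(x,\partial\Omega)^{-N_1}\qquad\text{for }\tfrac12<|x|<2 .$$
Hence $\tilde u$ is bounded in $L^q$ of this annulus for $q<1/N_1$.
By (e), $|\tilde u|\lesssim1$ on $\partial B_1$.
As $u$ is bounded, this proves $|u|\lesssim|x|^2$ for all $x$ and all $t\in[T/2,T)$.

Now let $t\ge3T/4$, $x\ne0$ and $\rho=\min\{|x|/2,r_0\}$.
Apply lemma \ref{away} to $\rho^{-2}u(\rho\,\cdot,\,t+\rho^2\,\cdot)$ at the point $x/\rho$.
This gives $|D^ku(x,t)|\le C_k\rho^{2-k}$.
\end{proof}

\subsection{The Blow-Up}

\begin{proof}[Proof of theorem \ref{full1}]
Proposition \ref{loss} gives \eqref{lower}, the bounds on $T$ and the bound on $\partial_tu$.
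Proposition \ref{quad} gives the rest of (1).

We claim that for every $r\le r_0$,
\begin{equation}\label{notflat}
\sup_{B_r\times(T-r^2,T)}|u|>\varepsilon_0r^2 .
\end{equation}
Otherwise (d) and Schauder estimates would bound $D^3u$ near $(0,T)$.
By proposition \ref{quad}, $\Lambda(t)$ would then stay bounded on $[0,T)$, contradicting (a).

Let $c_2=\varepsilon_0/(2C_2)$, and let $r$ be so small that $r^2\le c_2r^{2-\gamma}\le T/4$.
By \eqref{speed}, at each point of $B_r$ the value of $u$ changes by at most $\varepsilon_0r^2/2$ during $[T-c_2r^{2-\gamma},T]$.
So \eqref{notflat} implies
\begin{equation}\label{nondeg}
\sup_{B_r}|u(\cdot,t)|\ge\tfrac12\varepsilon_0r^2\qquad\text{for }T-c_2r^{2-\gamma}\le t\le T .
\end{equation}
At $t=T$, this and proposition \ref{quad} give the first claim of (2).
A second-order Taylor polynomial of $u(\cdot,T)$ at $0$ would be symmetric and hence zero, so none exists.

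For $t<T$ we have $|u(x,t)|\le\Lambda(t)|x|^3$.
Choosing $r$ with $c_2r^{2-\gamma}=T-t$ in \eqref{nondeg} gives $\Lambda(t)\ge\varepsilon_0/(2r)$, which is (3).

Finally, let $t_i$ maximize $\Lambda$ on $[0,T-1/i]$.
By (3), $t_i\to T$ and $\Lambda_i\to\infty$.
The rescaled solutions $u_i$ in (4) vanish to second order at $x=0$.
For $s\le0$ they satisfy $|D^2u_i|+|\partial_su_i|\lesssim1$ and $|D^3u_i|\le1$.
By Schauder estimates a subsequence converges in $C^\infty_{loc}$ to a solution $W$ with bounded Hessian.
By \eqref{speed}, $|\partial_su_i|\le C_2\Lambda_i^{-\gamma}|x|^\gamma$ on compact sets, so $W$ does not depend on $s$.

Choose $x_i$ with $|D^3u(x_i,t_i)|\ge\Lambda_i/2$.
Proposition \ref{quad} gives $\Lambda_i|x_i|\lesssim1$.
Hence $D^3W\not\equiv0$, and (4) follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{abr1}]
Choose $\beta\in(1,1+\alpha)$ and $u_0=K_0P\,e^{1-\sqrt{1+|x|^2}}$.
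If $u(\cdot,T_*)$ were $C^{1,\alpha}$ near $0$, symmetry would give $u(x,T_*)=O(|x|^{1+\alpha})$.
This contradicts \eqref{lower}.
\end{proof}

\begin{remark}
Adding a Laplacian in extra variables gives examples in every dimension $n>5$, singular along $\{0\}\times\R^{n-5}$.
We do not address \eqref{FN} in dimensions three and four, nor the stability of these singularities under perturbations that break the symmetry.
\end{remark}

\section{Gradient Flows of Convex Functionals}\label{secGF}

Fix $n\ge3$ and $\beta\in(\beta_n,1)$.
By the definition of $\beta_n$, we can choose $\tau$ with
\begin{equation}\label{tau}
\frac{2-\beta}{n+\beta}<\tau<\frac{n-1}{3(n+1)}\cdot\frac{n+\beta}{2-\beta}.
\end{equation}
Since $\beta<1$, the first inequality implies $(n+1)\tau>1$.

\subsection{The Functional}
On $\mathbb S_n\otimes\R^n$ define the $O(n)$-invariant seminorm
$$N_0(X)=\max_{\omega\in S^{n-1}}\Big\langle X,\ \frac12Y_1(\omega)-\frac\tau nY_3(\omega)\Big\rangle .$$

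\begin{lem}\label{norm}
The function $N_0$ is smooth near the compact set
$$\mathcal K=\{mE_1(\omega)+E_2(\omega):\ \beta\le m\le2,\ \omega\in S^{n-1}\}.$$
For $m$ in a neighborhood of $[\beta,2]$,
$$N_0(mE_1+E_2)=(1+\tau)m+n-2\tau>0 .$$
\end{lem}

\begin{proof}
We have $(n+2)(mE_1+E_2)=(n+m)Y_1+(2-m)Y_3$.
Take $X=mE_1(\omega')+E_2(\omega')$.
By lemma \ref{gram}, the quantity being maximized is
$$(n+m)s-\tau(2-m)Q(s),\qquad s=\omega\cdot\omega' .$$
Its value at $s=1$ exceeds its value at $s$ by
$$(n+m)(1-s)-\tau(2-m)(1-Q(s)).$$
By lemma \ref{gram} and the second inequality in \eqref{tau}, this is $\gtrsim1-s=\frac12|\omega-\omega'|^2$ for $m$ near $[\beta,2]$.
So the maximum is attained only at $\omega=\omega'$ and is nondegenerate.
It is positive because the quantity is odd in $s$.
Smoothness follows from the implicit function theorem.
\end{proof}

Let $\chi\ge0$ be a smooth radial function of integral one, supported in $\{\frac12\le|Y|\le1\}$.
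For $\eta>0$ put
$$N(X)=\int N_0(X+\eta|X|Y)\,\chi(Y)\,dY .$$
By \cite[Theorem 3.4.1]{Sch14}, $N$ is convex, positively homogeneous of degree one, and smooth away from $0$.
It is also nonnegative and $O(n)$-invariant.
Differentiating under the integral shows that $N\to N_0$ in $C^2$ near $\mathcal K$ as $\eta\to0$.

Choose a smooth convex $h$ with $h=0$ on $(-\infty,1]$ and $h'(s)=s$ on $[3,\infty)$.
For $\epsilon>0$ define
$$G(X)=\epsilon\big(|X|^2-\sqrt{1+|X|^2}\big)+h(N(X)).$$
This function is smooth, since $h\circ N$ vanishes near $0$.
It is $O(n)$-invariant, and $DG(0)=0$.
The Hessian of the first term lies between $\epsilon I$ and $2\epsilon I$.
The Hessian of the second is $h''\,DN\otimes DN+h'\,D^2N$, which is nonnegative.
It is bounded because $h'(N)\lesssim|X|$ and $|D^2N|\lesssim|X|^{-1}$.
So $G$ satisfies the bounds in \eqref{GF}.

\subsection{The Barrier}
For $u=f\Phi$ the map $\dv DG(Du)$ is equivariant.
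We write it as $\cN[f]\Phi$, with $\cN=\epsilon\cN_1+\cN_2$ corresponding to the two terms of $G$.
Let $\nu(q_1,q_2)=N(q_1E_1+q_2E_2)$.
Taking equivariant variations gives
$$\cN_2[f]=r^{1-n}\big(r^{n-1}h'(\nu)\nu_1\big)'-\frac{h'(\nu)\nu_2}r,$$
where $\nu$ and its partial derivatives $\nu_1,\nu_2$ are evaluated at $(f',f/r)$.

\begin{lem}\label{hypGF}
If $\eta$ and $\vartheta$ are small, and then $\epsilon$ is small, the operator $\cN$ satisfies (H1)--(H3) with $j=2$.
\end{lem}

\begin{proof}
Property (H1) holds for $\cN_1$ and $\cN_2$ separately, because both terms of $G$ have bounded Hessian.

For the profiles in (H2) we have $(f',f/r)=a\,(m,1)$ and $ra'=(m-1)a$.
Wherever $\nu>3$, homogeneity gives
$$\cN_2[f]=\frac f{r^2}\Big[\nu\big((n+m-2)\nu_1-\nu_2\big)+\xi m'\,\partial_{q_1}(\nu\nu_1)\Big],$$
where the bracket is evaluated at $(m,1)$.
Replace $N$ by $N_0$ and $\xi m'$ by $0$.
By lemma \ref{norm} we then have $\nu_1=1+\tau$ and $\nu_2=n-2\tau$, and the bracket becomes
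$$\big((1+\tau)m+n-2\tau\big)\big(\tau(n+m)-(2-m)\big).$$
By \eqref{tau} this is positive on $[\beta,2]$.
Hence the true bracket has a positive lower bound when $\eta$ and $\vartheta$ are small.
The condition $\nu>3$ holds once $a\ge\bar a$, for a suitable $\bar a\ge1$.
Since $|\cN_1[f]|\lesssim f/r^2$, property (H2) follows for small $\epsilon$.

Now let $f=Ar^2$.
Then $\nu$ is proportional to $r$, and $\nu_1,\nu_2$ are constant, so
$$r\,\cN_2[f]=h''(\nu)\,\nu\nu_1+h'(\nu)\big((n-1)\nu_1-\nu_2\big).$$
For $N_0$ we have $\nu_1>0$ and $(n-1)\nu_1-\nu_2=(n+1)\tau-1>0$.
Both signs persist for small $\eta$, so $\cN_2[f]\ge0$.

The map $u=f\Phi$ is harmonic, and $|Du|^2=(2n+4)a^2$ is proportional to $r^2$.
Therefore
$$\cN_1[f]\,\Phi=\dv\Big(\big(2-(1+|Du|^2)^{-1/2}\big)Du\Big)=\frac{2|Du|^2}{(1+|Du|^2)^{3/2}}\,\frac f{r^2}\,\Phi .$$
This gives (H3).
\end{proof}

\begin{proof}[Proof of theorem \ref{full2}]
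Take $f$, $K_0$ and $T_*$ from proposition \ref{barrier}, and put $w=f\Phi$.
For $t<T_*$ this map is smooth and decays exponentially.

The convex functional $\int(G(Du)-G(0))$ has a unique $L^2$ gradient flow starting at $u_0$ \cite{Bre73}.
The flow is locally bounded in time with values in $H^1$, and $\partial_tu$ is square integrable on finite time intervals.
By uniqueness it is equivariant, say $u=\tilde f\Phi$.
For a short time it agrees with the classical solution given by the local theory of strongly parabolic systems.

Let $z=(f-\tilde f)_+\Phi$.
Almost everywhere, $Dz=Dw-Du$ on $\{f>\tilde f\}$ and $Dz=0$ elsewhere.
Since a point has zero capacity, $z\in H^1(\R^n)$.
Using $\partial_tf\le\cN[f]$ and the convexity of $G$, we obtain
$$\frac d{dt}\,\frac12\int|z|^2=\int\langle\partial_tw-\partial_tu,z\rangle\le-\int_{\{f>\tilde f\}}\langle DG(Dw)-DG(Du),\,Dw-Du\rangle\le0 .$$
As $z=0$ initially, $\tilde f\ge f$ for all $t<T_*$.
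Since $u$ is continuous in time with values in $L^2$, letting $t\nearrow T_*$ completes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{abr2}]
Take $f_0=K_0r^2e^{1-\sqrt{1+r^2}}$.
A locally Lipschitz equivariant map vanishes at $0$ and so is $O(|x|)$ there.
Theorem \ref{full2} rules this out at time $T_*$, because $\beta<1$.
If $n\ge5$ we may take $\beta<0$, and then $u(\cdot,T_*)$ is unbounded near $0$.
\end{proof}

\appendix

\section{Computations for Invariant Functions}\label{appComp}

If $u$ is invariant under conjugation on $\mathbb S_3$, then $Du(gxg^T)=gDu(x)g^T$.
Differentiating in $g$ gives
\begin{equation}\label{equiv}
D^2u(x)[\Xi,x]=[\Xi,Du(x)]\qquad\text{for all antisymmetric }\Xi .
\end{equation}

\begin{proof}[Proof of lemma \ref{hess}]
Let $x$ be diagonal, and let $U=f(r)\cos3\theta$ be the restriction of $u$ to the plane of diagonal matrices.
Conjugation by the matrices $\diag(\pm1,\pm1,\pm1)$ shows that $D^2u(x)$ preserves this plane and each of the three off-diagonal coordinate lines.
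On the plane it is $D^2U$, which in the polar frame is the stated $2\times2$ block.

By \eqref{equiv}, the eigenvalue on the $il$ line is $\langle DU,e\rangle/\langle x,e\rangle$, where $e$ is normal to the wall $\{x_{ii}=x_{ll}\}$ in the plane.
The three walls are $\{\sin\theta_k=0\}$, where $\theta_k=\theta+2\pi k/3$.
The eigenvalues are therefore
$$\frac{U_r}r+\frac{U_\theta}{r^2}\cot\theta_k=bp-3a\sin3\theta_k\cot\theta_k=(b-3a)p-6a\cos\theta_k ,$$
where we used $\sin3t\cot t=\cos3t+2\cos t$.
The formula extends to the walls by continuity.
\end{proof}

\begin{proof}[Proof of lemma \ref{gram}]
The components of $\Phi$ are spherical harmonics of degree two.
Hence $|E_1|^2=1$, $|E_2|^2=2n$ and $\langle E_1,E_2\rangle=0$, and so $|Y_1|^2=2(n+2)$ and $|Y_3|^2=n(n+2)$.

On the unit sphere, $Y_1$ and $Y_3$ are the derivatives of the harmonic maps $r^2\Phi$ and $r^{-n}\Phi$.
Their components are thus spherical harmonics of degrees one and three.
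Each inner product in the lemma is $O(n)$-invariant, so it is a zonal harmonic in each variable.
The zonal harmonics of degrees one and three with value $1$ at $s=1$ are $s$ and $Q(s)$.
The mixed product is a multiple of both, so it vanishes.

The last claim follows from
$$(n-1)(1-Q(s))=(1-s)\big((n+2)(1+s+s^2)-3\big).\qedhere$$
\end{proof}

\section{Constants}

\begin{itemize}
\item $j$ is the degree of the smooth profile at the origin, and $\beta<j-1$ is the degree of the singular cone.
\item For \eqref{FN}, $j=3$ and $\beta\in(1,2)$. These determine $\kappa=(\beta-1)/4$ and $\vartheta=2\kappa$, and then $L$, $\bar a$ and $c_0$.
\item For \eqref{GF}, $j=2$ and $\beta\in(\beta_n,1)$. We choose $\tau$, then $\eta$ and $\vartheta$, then $L$, $\epsilon$, $\bar a$ and $c_0$.
\item In both cases $T_*$, $K$ and $K_0$ are chosen last, in proposition \ref{barrier}. They do not depend on the initial data.
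\end{itemize}

\begin{thebibliography}{NTV12}
\bibitem[And04]{And04} B. Andrews, \emph{Fully nonlinear parabolic equations in two space variables}, arXiv:math/0402235.
\bibitem[Bre73]{Bre73} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
\bibitem[CC95]{CC95} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, AMS, 1995.
\bibitem[CDY92]{CDY92} K.-C. Chang, W.-Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).
\bibitem[CIL92]{CIL92} M. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[Kry83]{Kry83} N. V. Krylov, \emph{Boundedly inhomogeneous elliptic and parabolic equations in a domain}, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983).
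\bibitem[Lie96]{Lie96} G. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem[Moo17]{Moo17} C. Mooney, \emph{Finite time blowup for parabolic systems in two dimensions}, Arch. Ration. Mech. Anal. 223 (2017).
\bibitem[Nir53]{Nir53} L. Nirenberg, \emph{On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953).
\bibitem[NS91]{NS91} J. Ne\v{c}as and V. \v{S}ver\'ak, \emph{On regularity of solutions of nonlinear parabolic systems}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 18 (1991).
\bibitem[NTV12]{NTV12} N. Nadirashvili, V. Tkachev and S. Vl\u{a}du\c{t}, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012).
\bibitem[NV12]{NV12} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{On axially symmetric solutions of fully nonlinear elliptic equations}, Math. Z. 270 (2012).
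\bibitem[NV13]{NV13} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular solutions of Hessian elliptic equations in five dimensions}, J. Math. Pures Appl. 100 (2013).
\bibitem[Sav07]{Sav07} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem[Sch14]{Sch14} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem[Sil22]{Sil22} L. Silvestre, \emph{Singular solutions to parabolic equations in nondivergence form}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022).
\bibitem[SJ95]{SJ95} J. Star\'a and O. John, \emph{Some (new) counterexamples of parabolic systems}, Comment. Math. Univ. Carolin. 36 (1995).
\bibitem[Sto23]{Sto23} M. Stolarski, \emph{Existence of mean curvature flow singularities with bounded mean curvature}, Duke Math. J. 172 (2023).
\bibitem[SY02]{SY02} V. \v{S}ver\'ak and X. Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002).
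\bibitem[Vel94]{V94} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (1994).
\bibitem[Wan92]{Wan92} L. Wang, \emph{On the regularity theory of fully nonlinear parabolic equations I, II}, Comm. Pure Appl. Math. 45 (1992).
\bibitem[Wan13]{Wan13} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013).
\end{thebibliography}

\end{document}
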